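# Monge's problem with smooth densities need not have a continuous solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every convex body in $\mathbb R^d$, $d\ge2$, there are smooth positive densities for which no optimal map in Monge's problem is continuous or of class $W^{1,1}$. Partial regularity fails as well. In the plane the discontinuity is stable under uniform perturbations, so it occurs for polynomial densities. We also prove a sharp positive result: in the plane, the monotone optimal map is continuous if the difference of the densities changes sign at most twice along every line. Neither "twice" nor "plane" can be relaxed.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be a convex body, that is, a compact convex set with nonempty interior. Throughout, the densities $f^\pm$ are continuous on $\Omega$, positive in its interior, and have equal integrals. We write $f=f^+-f^-$. Monge's problem is to minimize
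$$\int_\Omega |T(z)-z|\,f^+(z)\,dz\qquad\text{among maps with } T_\#f^+=f^-.$$
Optimal maps exist [EG, CFM, TW, A] and are usually not unique. Exactly one is monotone along transport rays [FM], and we denote it by $T^{\rm mon}$. All optimal maps have the same *transport density* $\sigma$, defined by
$$\int\varphi\,\sigma=\int_\Omega\int_0^1\varphi\big(z+t(T(z)-z)\big)\,|T(z)-z|\,f^+(z)\,dt\,dz .$$
For $T$ and $\sigma$, "continuous" means "equal almost everywhere to a continuous function".

We consider the basic regularity question: *if $f^\pm$ are smooth and positive on $\Omega$, is there a continuous optimal map?*

### Previous results

The known positive results are planar.

* Fragalà, Gelli and Pratelli [FGP] treated continuous positive densities with disjoint convex supports. They proved continuity of $\sigma$, and of $T^{\rm mon}$ away from the endpoints of rays.
* Li, Santambrogio and Wang [LSW2] proved continuity of $T^{\rm mon}$ for nested supports when one of the sets $\{f>0\}$, $\{f<0\}$ is convex (see also the account in [Dw]).

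The known negative results for smooth data restrict the Hölder or Sobolev exponent.

* Li, Santambrogio and Wang [LSW1] showed that $T^{\rm mon}$ need not be $C^{2/3+\varepsilon}_{\rm loc}$.
* Colombo and Indrei [CI] showed that it need not be $C^{1/2+\varepsilon}$ up to the boundary. They posed the problem of finding conditions on the data that ensure continuity of optimal maps.
* Dweik [Dw] showed that $\sigma$ need not lie in $W^{1,3}$ or in $W^{1,5}_{\rm loc}$.

To my knowledge the question above has remained open in every dimension $d\ge2$. There was reason to hope for a positive answer. The approximating costs $\sqrt{\varepsilon^2+|z-z'|^2}$ satisfy the Ma–Trudinger–Wang condition, and the eigenvalues of the Jacobian matrices of their optimal maps are locally bounded uniformly in $\varepsilon$ [LSW1].

### New results

**Theorem 1.** *Let $d\ge2$, let $\Omega\subset\mathbb R^d$ be a convex body, and let $f^+$ be continuous and positive on $\Omega$, for instance $f^+\equiv1$. Let $K\subset\operatorname{int}\Omega$ be nonempty, compact and nowhere dense. There is $f\in C_c^\infty(\operatorname{int}\Omega)$, of mean zero and arbitrarily small in $C^\infty$, such that the following holds for $f^-=f^+-f$.*

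*If an open set $O\subset\Omega$ meets $K$, then no optimal map is continuous on $O$ or belongs to $W^{1,1}(O)$. The same is true of $\sigma$.*

The measure of $K$ can be arbitrarily close to that of $\Omega$, so there is no partial regularity theorem for Monge's problem. For the quadratic cost, by contrast, the singular set is negligible [FK]. For smooth positive densities on smooth domains it has dimension at most $d-1$ [CLLLW].

**Theorem 2 (stability).** *For every convex body $\Omega\subset\mathbb R^2$ there are $h\in C_c^\infty(\operatorname{int}\Omega)$ of mean zero and $\delta>0$ with the following property. If*
$$\|f^+-f^--\varepsilon h\|_\infty<\varepsilon\delta\quad\text{for some }\varepsilon>0,$$
*then no optimal map is continuous in $\operatorname{int}\Omega$, and $\sigma$ is neither continuous nor $W^{1,1}_{\rm loc}$ there.*

*Consequently, on every planar convex body, and on the ball in every dimension $d\ge2$, there is a positive polynomial $f^-$ such that no optimal map from $f^+\equiv1$ to $f^-$ is continuous in the interior.*

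We say that $f$ *changes sign at most twice along every line* if there are no four collinear points at which, taken in order, $f$ has strictly alternating signs.

**Theorem 3 (a continuity criterion).** *Let $d=2$ and let $f^\pm$ be continuous and positive on $\Omega$. If $f$ changes sign at most twice along every line, then $T^{\rm mon}$ and $\sigma$ are continuous in $\operatorname{int}\Omega$. If $\Omega$ is strictly convex, they are continuous on $\Omega$.*

For densities on a common convex domain, this covers the convexity hypothesis of [LSW2]. It also covers every quadratic polynomial $f$.

**Theorem 4 (sharpness).**

*(a) There is a planar convex body on which $f^+=1$ and $f^-=1+x^3-\frac9{20}x$ are positive, have equal mass, and admit no optimal map that is continuous in the interior.*

*(b) For $d\ge3$ there are continuous positive densities on $[-1,1]^d$ such that $\{f>0\}$ and $\{f<0\}$ are both convex, but $T^{\rm mon}$ and $\sigma$ are discontinuous at the origin.*

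### The idea

We use the method of Dweik [Dw], which originates in [LSW1, CI]: choose the rays first, then choose densities that satisfy mass balance along them. Gluing infinitely many copies of one example also comes from [Dw].

In those papers the rays degenerate at an endpoint. We use instead the fact that mass balance on a ray involves a Jacobian weight. A profile with signs $+,-,+,-$ can then be balanced in two ways: as one long ray in a parallel family, or as two short rays in two fans. We place these two configurations on opposite sides of a line. The densities are smooth across that line, while the transport jumps.

Theorems 2 and 3 need a second ingredient, Lemma 6, which prevents planar rays from suddenly becoming shorter.

## 2. Standard facts

For a 1-Lipschitz function $u$ on $\Omega$, an oriented segment $[A,B]$ is *calibrated* if $u(B)-u(A)=|B-A|$. A *ray* is a maximal nondegenerate calibrated segment. The interior of a segment always means its relative interior. A *potential* is a maximizer of $-\int uf$ among 1-Lipschitz functions. We use the following facts; see [A, CFM, FM] and [S, Chapters 3–4].

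**(P1)** Potentials exist. If $u$ is a potential and $T$ is optimal, then $[z,T(z)]$ is calibrated for a.e. $z$. Conversely, if a transport map $T$ and a 1-Lipschitz function $u$ have this property, then $T$ is optimal and $u$ is a potential.

**(P2)** If a nondegenerate calibrated segment contains an interior point of another, then both lie in the same ray and have the same orientation.

**(P3)** The endpoints of rays form a Lebesgue null set. At almost every point lying on no ray of a potential, $f=\sigma=0$ and $T(z)=z$.

**(P4)** Among vector measures $V$ on $\Omega$ with $\operatorname{div}V=f$ in $\mathcal D'(\mathbb R^d)$, exactly one has least total mass. That mass equals $\max_u(-\int uf)$, and this *minimal flow* satisfies $|V|=\sigma$. In particular, suppose that $V\in L^1$ has divergence $f$, and that a 1-Lipschitz $u$ satisfies $\nabla u\cdot V=|V|$ a.e. Then $u$ is a potential and $\sigma=|V|$.

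## 3. The smooth counterexample

### The planar model

Write $z=(x,y)$ and $\Lambda=\{-5\}\times[0,\infty)$. Define
$$u(x,y)=\min\{\operatorname{dist}(z,\Lambda)-5,\,-x\}\quad(x\le0),\qquad u(x,y)=-u(-x,y)\quad(x\ge0).\tag{1}$$
The two formulas vanish on $x=0$, so $u$ is 1-Lipschitz. Its rays include:

* (a) the segments $[-5,5]\times\{y\}$ with $y\ge0$, oriented to the right;
* (b) the segments of negative slope from $(-5,0)$ to the parabola $y^2=-20x$ that are oriented to the right, and their mirror images in the $y$-axis, also oriented to the right;
* (c) the segments $[-y^2/20,\,y^2/20]\times\{y\}$ with $y<0$, oriented to the left.

Choose $G\in C_c^\infty(\mathbb R)$ vanishing outside $(-4,-1)$, with $G'>0$ on $(-4,-2)$ and $G'<0$ on $(-2,-1)$. Let $g$ be the odd function that equals $G'(x)/(x+5)$ on $[-4,0]$ and vanishes for $|x|\ge4$. Its primitive $F(x)=\int_{-4}^xg$ is even, and
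$$F(x)=\frac{G(x)}{x+5}+\int_{-4}^x\frac{G(t)}{(t+5)^2}\,dt\qquad(-4\le x\le0).\tag{2}$$
Hence $F>0$ on $(-4,4)$, and $F$ equals a constant $m>0$ on $[-1,1]$. In particular,
$$\int_{-4}^{-1}g(x)(x+5)\,dx=0,\qquad \int_{-4}^{-1}g(x)\,dx=m>0.\tag{3}$$

Let $\chi$ be smooth, zero on $(-\infty,-1]$, positive on $(-1,\infty)$, and equal to 1 on $[-\frac12,\infty)$. Set
$$h(x,y)=g(x)\,\chi\Big(\frac y{5-|x|}\Big)\,\chi(-y)$$
for $|x|\le4$, and $h=0$ elsewhere. Then $h\in C_c^\infty(\mathbb R^2)$, $h$ is odd in $x$, and $h(x,y)=g(x)$ for $|y|\le\frac12$.

Define a vector field $V$, vanishing for $|x|\ge4$, by
$$V=F(x)\chi(-y)\,(1,0)\quad(y>0),$$
$$V=\frac{G(x)}{x+5}\,\chi\Big(\frac y{x+5}\Big)\Big(1,\frac y{x+5}\Big)\quad(y<0,\ x<0),$$
and $V(x,y)=(V_1(-x,y),-V_2(-x,y))$ for $y<0<x$.

The field $(x+5)^{-1}(1,y/(x+5))$ is divergence free and tangent to the level sets of $y/(x+5)$. Therefore $\operatorname{div}V=h$ in both half-planes $\{\pm y>0\}$. The normal component $V_2$ vanishes on both sides of $y=0$, so $\operatorname{div}V=h$ in $\mathcal D'(\mathbb R^2)$.

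Where $V\neq0$ and $y<0$, we have $y^2\le16<20|x|$. Thus $V$ is everywhere directed along rays of type (a) or (b), and $\nabla u\cdot V=|V|$. By (P4), $V$ is the minimal flow for $h$. Note that
$$|V|=m\,\mathbf 1_{\{y>0\}}\quad\text{on }(-1,1)\times(-\tfrac12,\tfrac12).\tag{4}$$

### Proof of Theorem 1

In $\mathbb R^d$ write $z=(x,y,w)$ with $w\in\mathbb R^{d-2}$. Multiply $h$ and $V$ by a smooth nonnegative function of $w$ that equals 1 for $|w|\le1$ and 0 for $|w|\ge2$. Replace $u$ by $\max\{-\theta,\min\{u,\theta\}\}$, where $\theta=(40-|z|)_+$. This function is 1-Lipschitz, vanishes for $|z|\ge40$, and is unchanged for $|z|\le20$. We still have $\operatorname{div}V=h$ and $\nabla u\cdot V=|V|$.

Choose disjoint closed balls $\mathcal B_j=\overline B(z_j,40r_j)$ that avoid $K$ and lie in a fixed compact subset of $\operatorname{int}\Omega$, such that every open set meeting $K$ contains one of them. This can be done inductively along a countable base, because $K$ is closed and nowhere dense. Set
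$$f=\sum_j\varepsilon_j\,h\Big(\frac{z-z_j}{r_j}\Big),\qquad u_*=\sum_jr_j\,u\Big(\frac{z-z_j}{r_j}\Big),\qquad V_*=\sum_j\varepsilon_jr_j\,V\Big(\frac{z-z_j}{r_j}\Big).$$
If the $\varepsilon_j>0$ are small enough, then $f$ is smooth and as small in $C^\infty$ as we wish, and $f^-=f^+-f>0$. The function $u_*$ is 1-Lipschitz, $\operatorname{div}V_*=f$, and $\nabla u_*\cdot V_*=|V_*|$. So $u_*$ is a potential and $\sigma=|V_*|$. By (4), $\sigma$ jumps across a piece of hyperplane in every $\mathcal B_j$.

Now let $T$ be any optimal map, with first component $T_1$. Fix $j$, and translate and dilate so that $z_j=0$ and $r_j=1$. Put $M=\max\|f^\pm\|_\infty$ and $\tau=\varepsilon_jm/(2M)$. Consider
$$N(y,w)=\int_{-5}^0\big(T_1(x,y,w)\big)_+\,dx,\qquad |y|<\tfrac12,\ |w|<1.$$
All rays through the points involved lie in $\{|z|<20\}$, so they are the rays listed above.

For $y<0$, almost every such point is interior to a ray of type (b) or (c). All later points of that ray have $x<0$. By (P1) and (P2), $N=0$ a.e. on $\{y<0\}$.

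Next let $Y$ be a Borel subset of $(0,\frac12)\times\{|w|<1\}$. The tube $[-5,5]\times Y$ is a union of rays, so $T$ maps almost all of it into itself. On its left half $C=[-5,0]\times Y$ we have
$$\int_Cf=\varepsilon_jm|Y|=2M\tau|Y|.$$
So at least this much mass goes from $C$ to $(0,5]\times Y$. At most $M\tau|Y|$ of it can land in $(0,\tau]\times Y$. Hence $T_1>\tau$ on a subset of $C$ of volume at least $\tau|Y|$, and $\int_YN\ge\tau^2|Y|$.

As $Y$ was arbitrary, we conclude that
$$\min\{N,\tau^2\}=\tau^2\,\mathbf 1_{\{y>0\}}\quad\text{a.e.}$$
If $T$ were continuous, or of class $W^{1,1}$, near $\mathcal B_j$, then so would be the left side. This is impossible. ∎

## 4. Rays in the plane

### Needles

Let $u$ be 1-Lipschitz and $f$ continuous on a planar convex body. A *needle* for $(u,f)$ is a calibrated segment $[A,B]$, possibly a point, together with an affine weight $J\ge0$, $J\not\equiv0$, on $[0,1]$, such that the *flux*
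$$\Phi(t)=\int_0^tf(A+s(B-A))\,J(s)\,ds$$
satisfies $\Phi\ge0$ and $\Phi(1)=0$. The name is borrowed from localization theory [K]. The weight matters only up to a positive factor. We freely reparametrize nondegenerate needles affinely, and extend $J$ affinely to the whole line.

Two properties are immediate.

* A needle containing a point where $f\ne0$ is nondegenerate.
* If $(u_n,f_n)\to(u,f)$ uniformly, then any sequence of needles for $(u_n,f_n)$ has a subsequence converging to a needle for $(u,f)$. To see this, normalize $\int_0^1J=1$.

We recall the standard disintegration along rays [CFM, TW, FM] in the form we need. Let $u$ be a potential. Fix orthonormal coordinates and a number $x_0$. Let $E$ be the set of $y$ such that $(x_0,y)$ is interior to a ray $R_y$ along which $x$ increases. Write
$$R_y=\{(x,Y_x(y)):a(y)\le x\le b(y)\},\qquad Y_x(y)=y+(x-x_0)v(y).$$

**Lemma 5.** *The slope $v$ has an approximate derivative a.e. on $E$. With $J_y(x)=1+(x-x_0)v'(y)$, we have*
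$$|Y_x(E')|\le\int_{E'}|J_y(x)|\,dy\quad\text{for all $x$ and all Borel }E'\subset E.\tag{5}$$
*For a.e. $y\in E$, the pair $(R_y,J_y)$ is a needle, and any given optimal map pushes $f^+J_y\,\mathcal H^1|_{R_y}$ to $f^-J_y\,\mathcal H^1|_{R_y}$. On these needles $([A,B],J)$, representatives of $\sigma$ and $T^{\rm mon}$ are given by*
$$\sigma(z)J(z)=\int_A^zfJ\,d\mathcal H^1=\int_z^{T^{\rm mon}(z)}f^-J\,d\mathcal H^1.\tag{6}$$

*Proof.* By (P2), $v$ is $k$-Lipschitz on the compact set of those $y$ whose ray spans $[x_0-\frac1k,x_0+\frac1k]$. These sets exhaust $E$. This gives approximate differentiability, and the area formula gives (5).

For each rational $x$, (P2) shows that $Y_x$ is increasing on $\{a<x<b\}$. So $J_y\ge0$ on $[a(y),b(y)]$ for a.e. $y$. By the area formula, Lebesgue measure on the union of the open rays is $J_y(x)\,dx\,dy$.

By (P1)–(P3), an optimal map leaves every measurable union of rays invariant up to null sets, and it moves points forward. Hence, for a.e. $y$, it pushes $f^+J_y$ to $f^-J_y$. The mass crossing the abscissa $x$ is $\int_{a(y)}^xfJ_y$, which is therefore nonnegative and vanishes at $x=b(y)$. Formula (6) now follows from the definitions of $\sigma$ and of the monotone rearrangement. ∎

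Countably many such coordinate charts cover all rays. Assign each ray to one chart, and discard the exceptional rays and those contained in $\partial\Omega$. We call the remaining rays, with their weights, *good*.

Almost every point is interior to a good ray or lies on no ray. By (P3) and compactness, *every point where $f\neq0$ lies on a needle*.

Since $J$ is affine and nonnegative and the total flux vanishes, (6) gives
$$\sigma(z)\le2\|f\|_\infty\operatorname{dist}(z,\{A,B\}),\qquad (\min f^-)\,|T^{\rm mon}(z)-z|\le2\sigma(z).\tag{7}$$

### Persistence of rays

In general a limit of rays may be a proper part of a ray. The next lemma gives a lower bound for such limits.

**Lemma 6.** *Let $u_n$ be potentials for $f_n=f_n^+-f_n^-$, with $(u_n,f_n)\to(u,f)$ uniformly. Let $S=[\alpha,\omega]\times\{0\}$, oriented to the right, be calibrated by $u$ and have its interior in $\operatorname{int}\Omega$. Suppose that $g=f(\cdot,0)$ satisfies:*

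* *(H1) For some $x_0\in(\alpha,\omega)$, $g\ge0$ on $[\alpha,x_0]$ and $g\le0$ on $[x_0,\omega]$. Within $(\alpha,\omega)$, $g$ takes positive values arbitrarily near $\alpha$ and negative values arbitrarily near $\omega$.*
* *(H2) $\displaystyle\int_\alpha^\omega g(x)(x-\alpha)\,dx\le0\le\int_\alpha^\omega g(x)(\omega-x)\,dx$.*

*If $z_n$ converges to an interior point of $S$, then for large $n$ the point $z_n$ is interior to a ray of $u_n$. Every subsequential limit of these rays contains $S$.*

*Proof.* For $\gamma<x_0$ put $L_\gamma(x)=(x-\gamma)/(x_0-\gamma)$. If $J$ is affine with $J(x_0)=1$, then $J-L_\gamma=J(\gamma)\frac{x_0-x}{x_0-\gamma}$. By (H1), on $[\alpha,\omega]$ we have
$$gJ\ge gL_\gamma\ \text{ if }J(\gamma)\ge0,\qquad gJ\le gL_\gamma\ \text{ if }J(\gamma)\le0.\tag{8}$$

**Step 1: choice of cross-sections.** Fix $\alpha<c<x_1<x_0$ with $g>0$ on $[c,x_1]$. The point $x_1$ may be taken arbitrarily close to $\alpha$. The function $H(t)=\int_{x_1}^tgL_c$ is positive on $(x_1,x_0]$. By (8) and (H2),
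$$H(\omega)\le\int_{x_1}^\omega gL_\alpha<\int_\alpha^\omega gL_\alpha\le0.$$
Let $t_*\in(x_0,\omega)$ be the first zero of $H$ after $x_1$. Since $L_c(x_1)>0$, we have $\int_{x_1}^{t_*}gL_{x_1}<H(t_*)=0$. Also, $g$ takes negative values arbitrarily close to $t_*$ on its left. So we can fix $x_2\in(x_0,t_*)$ with
$$g(x_2)<0,\qquad \int_{x_1}^{x_2}gL_{x_1}<0,\qquad H>0\text{ on }(x_1,x_2].\tag{9}$$

**Step 2: needles through these cross-sections.** Consider a needle for $(u,f)$ through $(c,0)$, $(x_1,0)$ or $(x_2,0)$. It is nondegenerate, so by (P2) it is a segment $[a,b]\times\{0\}$ oriented to the right.

We have $a<x_0<b$. Indeed, if the needle contains $c$ or $x_1$ and $b\le x_0$, then $\Phi(b)>0$. If it contains $x_2$ and $a\ge x_0$, then $\Phi$ takes a negative value. Normalize $J(x_0)=1$. We claim:

1. if the needle contains $c$, then $b>x_2$;
2. if it contains $x_1$, then $J(x_2)>0$;
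3. if it contains $x_2$, then $J(x_1)>0$.

Suppose that the needle contains $x_1$ and that $J(c)\ge0$. If $b\le x_2$, then (8) and (9) give
$$0=\Phi(b)\ge\int_{x_1}^bgJ\ge H(b)>0.$$
So $b>x_2$, and hence $J(x_2)>0$. This proves claim 1, and claim 2 when $J(c)\ge0$. If $J(c)<0$, then $J$ is increasing and claim 2 is clear.

Suppose that the needle contains $x_2$ and that $J(x_1)\le0$. Then $a\ge x_1$, and
$$0\le\Phi(x_2)=\int_a^{x_2}gJ\le\int_a^{x_2}gL_{x_1}\le\int_{x_1}^{x_2}gL_{x_1}<0.$$
This contradiction proves claim 3.

All these conclusions are strict inequalities. By compactness of needles, there is $r>0$ such that, for large $n$, they also hold for every needle of $(u_n,f_n)$ through a point $(x,y)$ with $x\in\{c,x_1,x_2\}$ and $|y|\le r$. Precisely, such a needle is a rightward graph over an interval $[a,b]$ with $a<x_0<b$, and it satisfies the corresponding claim. Its slope tends to zero as $y\to0$ and $n\to\infty$. We may also assume that $f_n\neq0$ at all these points, so that each of them lies on a needle.

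**Step 3: comparing lengths in a trapezoid.** Fix a small $\rho>0$. For large $n$, choose needles of $(u_n,f_n)$ through $(c,\rho)$ and $(c,-\rho)$, and call them *walls*. By claim 1 they extend beyond $[x_1,x_2]$ on both sides. If $\rho$ is small enough, they stay in $\{|y|<r\}$ over $[x_1,x_2]$. Over this interval they also stay a distance $\rho'>0$ from the axis, with $\rho'$ independent of large $n$. Otherwise a limit of walls would meet the interior of $S$ transversally, contrary to (P2).

For $i=0,1,2$, let $I_i$ be the open interval of heights between the walls at $x=x_i$. Write $x_0=\lambda_1x_1+\lambda_2x_2$ with $\lambda_i>0$ and $\lambda_1+\lambda_2=1$. Since the walls are straight,
$$|I_0|=\lambda_1|I_1|+\lambda_2|I_2|.$$

Use the notation of Lemma 5 for $u_n$. For $i=1,2$, let $E_i$ be the set of $y\in E\cap I_0$ such that $R_y$ reaches $x=x_i$. Every point of $\{x_i\}\times I_i$ lies on a needle crossing $x=x_0$, and no ray can cross a wall over $[x_1,x_2]$. Hence $I_i=Y_{x_i}(E_i)$, and (5) yields
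$$|I_0|\le\int_{I_0}\Big(\lambda_1J_y(x_1)\mathbf 1_{E_1}(y)+\lambda_2J_y(x_2)\mathbf 1_{E_2}(y)\Big)\,dy.$$
Now $\lambda_1J_y(x_1)+\lambda_2J_y(x_2)=1$. So the integrand equals 1 on $E_1\cap E_2$. By claims 2 and 3, it is strictly less than 1 almost everywhere else. Therefore $E_1\cap E_2$ has full measure in $I_0$.

Limits of calibrated segments are calibrated. So for large $n$, *every* point $(x_0,y)$ with $|y|<\rho'$ is interior to a ray of $u_n$ that reaches back to $x=x_1$.

**Step 4: conclusion.** The hypotheses are invariant under the reflection
$$(u,f)\mapsto(-u(-x,y),\,-f(-x,y)).$$
So, given $x_3<\omega$ arbitrarily close to $\omega$, there is $\rho''>0$ such that for large $n$ all the rays through $\{x_0\}\times[-\rho'',\rho'']$ span $[x_1,x_3]$.

By (P2) and compactness, their slopes depend continuously on $y$. They therefore fill the region between the two extreme rays over $[x_1,x_3]$. As in Step 3, the extreme rays stay a fixed distance from the axis. So the filled region contains a neighbourhood of $(x_1,x_3)\times\{0\}$ that does not depend on $n$. Letting $x_1\to\alpha$ and $x_3\to\omega$ proves the lemma. ∎

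### An obstruction to continuity

Suppose that an optimal map $T$ is continuous in $\operatorname{int}\Omega$. Call a nondegenerate needle $(I,J)$ *compatible* if it meets $\operatorname{int}\Omega$ and $T$ pushes $f^+J\,\mathcal H^1|_I$ to $f^-J\,\mathcal H^1|_I$. By Lemma 5, almost every good ray is compatible.

**Lemma 7.** *A nondegenerate limit of compatible needles that meets $\operatorname{int}\Omega$ is compatible. If $(I,J)$ and $(I',J')$ are compatible, then*
$$\int_{I\cap I'}fJ\,d\mathcal H^1\le0.$$

*Proof.* By convexity, the interior of the limit segment lies in $\operatorname{int}\Omega$. The first statement follows by testing the push-forward identity with continuous functions and applying dominated convergence.

For the second, $T$ maps almost every point of $I$ into $I$, and almost every point of $I'$ into $I'$. So it maps almost all of $I\cap I'$ into $I\cap I'$. The push-forward identity on $I$ gives $\int_{I\cap I'}f^+J\le\int_{I\cap I'}f^-J$. ∎

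## 5. Proof of Theorem 2

After a translation and a dilation, assume that $[-6,6]^2\subset\Omega$. Let $g,G,F,h,V$ be as in the planar model. Dividing both densities by $\varepsilon$, we may take $\varepsilon=1$.

If no $\delta$ works, there are densities with $f_n=f_n^+-f_n^-\to h$ uniformly, for each of which the conclusion fails. We show that, along a subsequence, the conclusion holds for large $n$.

Passing to a subsequence, potentials $u_n$ with $u_n(0)=0$ converge uniformly to a potential $\bar u$ for $h$. Since $\int\nabla\bar u\cdot V=\int|V|$, we have $\nabla\bar u=V/|V|$ a.e. where $V\neq0$. By Fubini's theorem and continuity, $\bar u$ calibrates the following *model segments*, all oriented to the right:

* $[-4,4]\times\{y\}$ for $0\le y\le1$;
* $\{y=p(x+5),\ -4\le x\le-1\}$ for $-1\le p\le0$, and their mirror images.

Let $U$ be an open disc centred at $(-2,0)$ of radius at most $\frac1{10}$. For $z=(x,y)\in\overline U$, let $S_z$ be the part over $[-4,-1]$ of the model segment through $z$. Its slope is $p(z)=\min\{y,0\}/(x+5)$. Its line stays in $\{|y|<\frac12\}$ over $[-4,4]$, so $h=g(x)$ on that whole line.

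By (3),
$$\int_{-4}^{-1}g(x)(x+4)\,dx=-m,\qquad \int_{-4}^{-1}g(x)(-1-x)\,dx=4m.$$
So Lemma 6 applies to every $S_z$, after a rigid motion. By symmetry it also applies to $[1,4]\times\{y\}$ for $0\le y\le\frac1{10}$. In particular, by compactness of $\overline U$, for large $n$ every point of $\overline U$ is interior to a rightward ray of $u_n$ spanning $[-3,-\frac32]$. We parametrize these rays by $x$ and normalize $J(-2)=1$.

**Step 1: a dichotomy.** Suppose that good rays of $u_n$ through points $z_n\to z\in\overline U$, with $z_n\in\overline U$, converge to a needle over $[a,b]$ with weight $J$. By Lemma 6 this needle contains $S_z$, so $a\le-4$ and $b\ge-1$.

* *Short case: $b\le1$.* Then $\int_{-4}^{-1}gJ=0$, and (3) forces $J=(x+5)/3$.
* *Long case: $b>1$.* The needle has slope $p(z)\le0$ and meets the interior of a model segment in $\{x>1\}$, whose slope is nonnegative. By (P2), $p(z)=0$, so $z$ has height $y\ge0$. Lemma 6 applied to $[1,4]\times\{y\}$ gives $b\ge4$. Thus $\int_{-4}^4gJ=0$. Since $\int g=0$ and $\int xg=-\int F\ne0$, this forces $J=1$.

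Call a good ray of $u_n$ through $U$ *short* if $J'>\frac16$, and *long* otherwise. Limits of short rays fall in the short case, and limits of long rays in the long case. By (6), as $n\to\infty$, uniformly for $z\in U$,
$$\sigma_n(z)=\begin{cases}s(z)+o(1)&\text{on short rays},\\ F(x)+o(1)&\text{on long rays},\end{cases}\qquad s(z):=\sqrt{1+p(z)^2}\,\frac{G(x)}{x+5}.\tag{10}$$
By (2), $s(-2,0)<F(-2)$. We take $U$ so small that $\max_{\overline U}s<\min_{\overline U}F$.

**Step 2: both types occur.** Near a fixed point of $U$ with $y<0$, all good rays are short for large $n$, because the long case requires $y\ge0$.

The minimal flows $V_n$ have masses $-\int u_nf_n\to\int|V|$. By the uniqueness in (P4), they converge weakly to $V$. With $U^+=U\cap\{y>0\}$, lower semicontinuity gives
$$\liminf_n\int_{U^+}\sigma_n\ge\int_{U^+}F.$$
By (10), long rays therefore cover a subset of $U$ of positive measure for large $n$.

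Hence $\sigma_n|_U$ essentially omits an interval of values, and takes values on each side of it on sets of positive measure. Since $U$ is connected, $\sigma_n$ is neither continuous nor $W^{1,1}$ on $U$.

**Step 3: no continuous map.** Suppose that, for infinitely many $n$, some optimal map $T_n$ is continuous in $\operatorname{int}\Omega$. The points of $U$ on compatible long rays and those on compatible short rays form two nonempty sets with dense union. By connectedness, their closures share a point $z_n\in U$.

Taking limits at fixed $n$, Lemma 7 gives compatible needles $(I_n,J_n)$ and $(I_n',J_n')$ through $z_n$. They are limits of long rays and of short rays respectively. Both span $[-3,-\frac32]$, so they are collinear by (P2).

Now let $n\to\infty$ along a subsequence. By a diagonal argument, these needles converge to needles in the long case and the short case respectively. So $J_n\to1$, and $I_n\cap I'_n$ converges to a horizontal segment over $[a,b]$ with $a\le-4$ and $-1\le b\le1$. Therefore
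$$\int_{I_n\cap I_n'}f_nJ_n\,d\mathcal H^1\longrightarrow\int_a^bg=m>0.$$
This contradicts Lemma 7, and proves the first part of the theorem.

**Step 4: polynomials.** In the plane, take a polynomial $P$ of mean zero on $\Omega$ with $\|P-h\|_\infty<\delta$. Set $f^-=1-\varepsilon P$ with $\varepsilon$ small.

For the unit ball in $\mathbb R^d$ with $d\ge3$, write $z=(x,z')$ and $\pi(z)=(x,|z'|)$. The image of the ball is a half-disc $\Delta$ with coordinates $(x,r)$. Take $h$ and $\delta$ for $\Delta$. The function $h/r^{d-2}$ is continuous on $\Delta$. By the Stone–Weierstrass theorem there is a polynomial $P(x,r^2)$ with
$$\|r^{d-2}P-h\|_\infty<\delta,\qquad \int_\Delta r^{d-2}P=0.$$
Set $f^+=1$ and $f^-=1-\varepsilon P(x,|z'|^2)$ with $\varepsilon$ small. Up to a common constant, their images under $\pi$ are $r^{d-2}$ and $r^{d-2}(1-\varepsilon P)$. The first part of the theorem applies to this planar pair.

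Let $u$ be a potential for the planar pair. Rotating a planar optimal map gives a transport calibrated by $u\circ\pi$, so $u\circ\pi$ is a potential on the ball. Any optimal map $T$ on the ball thus satisfies, for a.e. $z$,
$$|T(z)-z|=u(\pi T(z))-u(\pi z)\le|\pi T(z)-\pi z|.$$
This forces $z$ and $T(z)$ to lie in the same meridian half-disc. By Fubini's theorem, $T$ restricts to a planar optimal map on almost every meridian half-disc. So $T$ is not continuous in the open ball. ∎

## 6. Proof of Theorem 3

Fix a potential $u$. Let $D$ be the set, of full measure, of points that are interior to a good ray or lie on no ray. On $D$ we use the representatives (6), with $\sigma=0$ and $T^{\rm mon}(z)=z$ off the rays.

Let $z\in\operatorname{int}\Omega$, or let $z\in\Omega$ be arbitrary if $\Omega$ is strictly convex. It suffices to show that, for $z_n\in D$ with $z_n\to z$, the values $\sigma(z_n)$ and $T^{\rm mon}(z_n)$ have limits depending only on $z$. Passing to subsequences, we may assume that no $z_n$ lies on a ray, or else that their good rays converge to a needle.

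Call $z$ *active* if it is interior to a ray on which $f$ is positive somewhere before $z$ and negative somewhere after $z$.

**Case 1: $z$ is not active.** We claim that $\sigma(z_n)\to0$. This is clear if the $z_n$ lie on no ray. It follows from (7) if $z$ is not interior to the limit needle. In the remaining case, $f\le0$ on the part of the limit needle before $z$, or $f\ge0$ on the part after $z$. Either way the flux at $z$ vanishes, and (6) gives the claim. By (7), we also get $T^{\rm mon}(z_n)\to z$.

**Case 2: $z$ is active.** Choose coordinates in which its ray $R$ lies on the $x$-axis and points to the right. The interior of $R$ lies in $\operatorname{int}\Omega$. Put
$$g=f|_R,\qquad \alpha=\inf\{g>0\},\qquad \omega=\sup\{g<0\}.$$
Then $z$ is interior to $S=[\alpha,\omega]\times\{0\}$.

There are no $s<t$ in $(\alpha,\omega)$ with $g(s)<0<g(t)$, since that would produce the sign pattern $+,-,+,-$. Hence (H1) holds for some $x_0$.

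Moreover, $g\le0$ before $\alpha$ and $g\ge0$ after $\omega$. So the flux of any needle contained in $R$ vanishes outside $(\alpha,\omega)$.

To check (H2), take $c\in(\alpha,x_0)$ with $g(c)>0$, and a needle through $(c,0)$. It lies in $R$ and has $a\le c<x_0<b$. Normalize $J(x_0)=1$ and put $b'=\min\{b,\omega\}$. By (8),
$$0\ge-\Phi(c)=\int_c^{b'}gJ\ge\int_c^{b'}gL_c\ge\int_c^\omega gL_c.$$
Letting $c\to\alpha$ gives the first inequality in (H2). The second follows by reflection.

Apply Lemma 6 to the constant sequence $(u_n,f_n)=(u,f)$. For large $n$ the points $z_n$ lie on rays, and the limit needle contains $S$. Its weight $J=1+\kappa(x-x_0)$ satisfies $\int_\alpha^\omega gJ=0$. Since $\int_\alpha^\omega g(x)(x-x_0)\,dx<0$, this determines $\kappa$ independently of the sequence.

The flux at $z$ equals $\int_\alpha^zgJ$, so it is determined too. Since $f^->0$, formula (6) determines both limits. ∎

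## 7. Proof of Theorem 4

### (a) A cubic example

Here we prescribe the rays and the densities, and use the shape of the domain to achieve mass balance. Let $g(x)=x(\frac9{20}-x^2)$, so that $f=g(x)$. Put
$$F(x)=\int_{-1}^xg=\tfrac14(1-x^2)\big(x^2+\tfrac1{10}\big),$$
$$\Gamma(x)=\int_0^xg(t)(t+2)\,dt=\tfrac9{20}x^2+\tfrac3{20}x^3-\tfrac12x^4-\tfrac15x^5.$$
On $[-1,0]$, $\Gamma$ first increases and then decreases. Also $\Gamma(-1)=\Gamma(0)=0$ and $\Gamma'(-1)=\frac{11}{20}$.

Let $u$ be given by (1) with 5 replaced by 2, also in the definition of $\Lambda$. The line $y=-p(x+2)$ meets the parabola $y^2=-8x$ at the abscissa
$$b(p)=2\,\frac{1-\sqrt{1+p^2}}{1+\sqrt{1+p^2}}=-\tfrac12p^2+O(p^4).$$
By the implicit function theorem, the equation $\Gamma(a(p))=\Gamma(b(p))$ has an analytic solution
$$a(p)=-1+\tfrac9{44}p^4+O(p^6).$$
The points $(a(p),-p(a(p)+2))$, for small $p\ge0$, form an analytic graph $x=-\xi(y)$, $y\le0$, with $\xi(y)=1-\frac9{44}y^4+O(y^6)$. Set $\xi=1$ for $y\ge0$. For small $p_0>0$, the function $\xi$ is concave on $[-2p_0,1]$. Hence
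$$\Omega=\{(x,y):\ p_0(|x|-2)\le y\le1,\ |x|\le\xi(y)\}$$
is a convex body, and $f^-=1-g>0$ on it.

Up to a null set, $\Omega$ is partitioned into the following rays of $u$, listed with their Jacobian weights.

* The segments $[-1,1]\times\{y\}$ with $y>0$. They have weight 1 and flux $F$.
* The segments $\{y=-p(x+2),\ a(p)\le x\le b(p)\}$ with $0<p<p_0$, and their mirror images. The former have weight $x+2$ and flux $\Gamma(x)-\Gamma(a(p))$.
* The horizontal sections of $\Omega\cap\{y<0,\ |x|\le y^2/8\}$, oriented to the left, with weight 1. They are symmetric about $x=0$, and $g$ has the sign of $x$ on them.

Each of these is a needle. So $f^\pm$ have equal mass, and monotone rearrangement along these rays is a transport calibrated by $u$. By (P1), $u$ is a potential.

Suppose that some optimal map were continuous in $\operatorname{int}\Omega$. Letting $y\downarrow0$ in the first family and $p\downarrow0$ in the second, Lemma 7 shows that $([-1,1]\times\{0\},\,1)$ and $([-1,0]\times\{0\},\,x+2)$ are both compatible. It then gives $\int_{-1}^0g\le0$. But $\int_{-1}^0g=F(0)=\frac1{40}$. ∎

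### (b) Higher dimensions

It suffices to treat $d=3$ and then add dummy variables. We prescribe the rays as the normals to a surface, modelled on the classical examples of functions with continuous Laplacian and discontinuous Hessian.

Write $z=(x,y)$ with $y\in\mathbb R^2$. Let $\zeta$ be a smooth cutoff supported in $\{|y|<\frac14\}$ and equal to 1 near 0. Put
$$\mu(y)=\varepsilon\sin\log\log\frac1{|y|},\qquad \phi(y)=\zeta(y)\,\mu(y)\,y_1y_2.$$
Then $\phi$ is smooth away from 0 and has $C^{1,1}$ norm $O(\varepsilon)$. As $y\to0$,
$$D^2\phi=\mu\begin{pmatrix}0&1\\1&0\end{pmatrix}+o(1).$$
For small $\varepsilon$, the map
$$\Psi(x,y)=\big(x,\ y-(x-\phi(y))\nabla\phi(y)\big)$$
is a bi-Lipschitz homeomorphism of $\Omega=[-1,1]^3$, smooth off the $x$-axis.

The squared distance from $\Psi(x,y)$ to $(\phi(y'),y')$ is strictly convex in $y'$ and has a critical point at $y'=y$. So the signed distance to the graph $\{x=\phi(y)\}$ calibrates each segment $\Psi([-1,1]\times\{y\})$.

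The Jacobian $J$ of $\Psi$ is $1+O(\varepsilon)$. As $y\to0$, uniformly in $x$,
$$J(x,y)=1-\mu(y)^2x^2+o(1).$$
Hence
$$\lambda(y)=\int_{-1}^0|x|\,J(x,y)\,dx\Big/\int_0^1x\,J(x,y)\,dx$$
extends continuously to $y=0$, with value 1. Define $f(\Psi(x,y))=-x/2$ for $x\le0$ and $f(\Psi(x,y))=-\lambda(y)x/2$ for $x\ge0$. Set $f^-=1$ and $f^+=1+f$.

These densities are continuous and positive. The sets $\{f>0\}$ and $\{f<0\}$ are the two halves $\{x<0\}$ and $\{x>0\}$ of the cube. Each segment with $y\ne0$ is balanced for the weight $J$ and has nonnegative flux. By (P1), monotone rearrangement along the segments is optimal, so it is $T^{\rm mon}$. Both $T^{\rm mon}$ and $\sigma$ are given by (6), and these representatives are continuous off the axis.

Write $T^{\rm mon}(\Psi(0,y))=\Psi(\tau(y),y)$. As $y\to0$, formula (6) gives
$$\sigma(\Psi(0,y))=\frac14-\frac{\mu^2}8+o(1),\qquad \tau-\frac{\mu^2\tau^3}3=\frac14-\frac{\mu^2}8+o(1).$$
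Along a sequence $y\to0$ with $\mu=0$, both $\sigma$ and $\tau$ tend to $\frac14$. Along a sequence with $\mu=\varepsilon$, neither does. So neither $\sigma$ nor $T^{\rm mon}$ has a representative that is continuous at the origin. ∎

**Remark.** Two questions are not settled here. One is whether smooth data force $T^{\rm mon}$ or $\sigma$ to be in $BV_{\rm loc}$. The other is whether the stability in Theorem 2 holds for $d\ge3$ without rotational symmetry.

## References

[A] L. Ambrosio, *Lecture notes on optimal transport problems*, Lecture Notes in Math. 1812, Springer, 2003, 1–52.

[CFM] L. Caffarelli, M. Feldman, R. McCann, *Constructing optimal maps for Monge's transport problem as a limit of strictly convex costs*, J. Amer. Math. Soc. 15 (2002), 1–26.

[CI] M. Colombo, E. Indrei, *Obstructions to regularity in the classical Monge problem*, Math. Res. Lett. 21 (2014), 697–712.

[CLLLW] S. Chen, Q.-R. Li, Y. Li, J. Liu, X. Wu, *Hausdorff dimension of the singular set in optimal transport*, arXiv:2610.28228.

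[Dw] S. Dweik, *Lack of regularity of the transport density in the Monge problem*, arXiv:1704.07180.

[EG] L. C. Evans, W. Gangbo, *Differential equations methods for the Monge–Kantorovich mass transfer problem*, Mem. Amer. Math. Soc. 137 (1999), no. 653.

[FGP] I. Fragalà, M. S. Gelli, A. Pratelli, *Continuity of an optimal transport in Monge problem*, J. Math. Pures Appl. 84 (2005), 1261–1294.

[FK] A. Figalli, Y.-H. Kim, *Partial regularity of Brenier solutions of the Monge–Ampère equation*, Discrete Contin. Dyn. Syst. 28 (2010), 559–565.

[FM] M. Feldman, R. McCann, *Uniqueness and transport density in Monge's mass transportation problem*, Calc. Var. Partial Differential Equations 15 (2002), 81–113.

[K] B. Klartag, *Needle decompositions in Riemannian geometry*, Mem. Amer. Math. Soc. 249 (2017), no. 1180.

[LSW1] Q.-R. Li, F. Santambrogio, X.-J. Wang, *Regularity in Monge's mass transfer problem*, J. Math. Pures Appl. 102 (2014), 1015–1040.

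[LSW2] Q.-R. Li, F. Santambrogio, X.-J. Wang, *Continuity for the Monge mass transfer problem in two dimensions*, Arch. Ration. Mech. Anal. 231 (2019).

[S] F. Santambrogio, *Optimal Transport for Applied Mathematicians*, Birkhäuser, 2015.

[TW] N. S. Trudinger, X.-J. Wang, *On the Monge mass transfer problem*, Calc. Var. Partial Differential Equations 13 (2001), 19–31.
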